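\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{de}[theo]{Definition}
\newtheorem{de-pr}[theo]{Definition-Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\D{\mathbb{D}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\s{\mathfrak{s}}
\def\Diff{\mathrm{Diff}(S^1)}
\def\Homeo{\mathrm{Homeo}(S^1)}

\begin{document}

\title{Thompson's group $T$ as a lattice in the diffeomorphism group of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\bf Abstract}
\end{center}
We construct a $\sigma$-finite measure on the homeomorphism group of the circle which is left invariant under all smooth diffeomorphisms and right invariant under Thompson's group $T$, and for which $T$ has a fundamental domain of measure one. The key fact is that a diffeomorphism changes the ideal Poisson--Delaunay tessellation of the hyperbolic plane by only finitely many flips. As a consequence, every separable unitary representation of $T$ induces a continuous unitary representation of $\Diff$. We then show that the mean algebraic number of pentagon relations met by a two-parameter family of diffeomorphisms is $6/\pi^2$ times the integral of the Gelfand--Fuks form. This gives a geometric extension of $\Diff$ by a group of random braids, which has the Bott--Virasoro group as a quotient and answers a question of Kapoudjian and Sergiescu.

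\section{Introduction}

Much of the work on Thompson's group $T$ has been guided by the idea that it resembles a lattice in the group $\Diff$ of orientation-preserving smooth diffeomorphisms of the circle. Our aim is to turn this idea into a theorem.

The evidence for it is varied. Ghys and Sergiescu \cite{gh-se} embedded $T$ in $\Diff$ and found in its cohomology a discrete counterpart of the Godbillon--Vey class. Penner \cite{pe} and Imbert \cite{im} showed that $T$ is the modular group of a universal Teichm\"uller space. Greenberg and Sergiescu \cite{gr-se} obtained the discrete Godbillon--Vey class from an extension $A_T$ of $T$ by the infinite braid group $B_\infty$. Kapoudjian and Sergiescu \cite{ka-se} compared $A_T$ with the Pressley--Segal extension, using the Burau representation. They state the lattice analogy explicitly, and they ask whether $\Diff$ has a corresponding geometric extension, and with what kernel. Later, Jones \cite{jo1} built unitary representations of $T$ in the hope of reaching $\Diff$ by a continuum limit, and then proved that even the rotations can act discontinuously \cite{jo2}.

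What has been missing is the defining property of a lattice, an invariant measure of finite covolume. Such a measure is what allows one to induce representations and cocycles from a lattice to the ambient group. It cannot live on $\Diff$ itself, because by the Mackey--Weil theorem a Polish group with a nonzero $\sigma$-finite invariant measure is locally compact. We find it on the group $\Homeo$ of orientation-preserving homeomorphisms, in which $\Diff$ is dense.\\

{\it Main Theorem -- There is a $\sigma$-finite Borel measure $m$ on $\Homeo$ with the following properties.
\begin{enumerate}
\item It is invariant under left translation by $\Diff$ and under right translation by $T$.
\item There is a Borel set $\mathcal F$ with $m(\mathcal F)=1$ whose translates $\mathcal F\gamma$, $\gamma\in T$, are disjoint and cover $m$-almost all of $\Homeo$.
\end{enumerate}}

It follows that unitary representations of $T$, those of Jones included, induce continuous unitary representations of $\Diff$ (Theorem \ref{ind}). It also follows that every subgroup of $\Diff$ which is discrete in the uniform topology is a subgroup of $T$ in the sense of measure equivalence (Corollary \ref{me}).

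The construction is explicit. The positive tangent vectors of the circle carry an infinite measure invariant under $\Diff$, and we take a Poisson cloud of such vectors. Viewed as horocycles, they determine a Delaunay tessellation of the hyperbolic disc by ideal triangles. The law of the cloud is invariant under all diffeomorphisms, while the Delaunay rule is invariant only under M\"obius maps. However, a diffeomorphism agrees with a M\"obius map to second order at each point. We show that, as a result, it almost surely changes the tessellation by {\it finitely many flips} (Theorem \ref{flips}). Finite sequences of flips are described by $T$.

A two-parameter family of diffeomorphisms also meets pentagon relations between flips, and their mean algebraic number can be computed exactly. It is $6/\pi^2$ times the integral of the right invariant form defined by the Gelfand--Fuks cocycle
$$\Theta(f_1,f_2)=\int_{S^1}(f_1'f_2''-f_1f_2')\,dx$$
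(Theorem \ref{mean}). If each edge of the tessellation carries a puncture, a pentagon relation becomes a half-twist. In this way we get an extension
$$1\to\mathcal B\longrightarrow\mathcal A\longrightarrow\Diff\to1,$$
where $\mathcal B$ is the group of random elements of $B_\infty$ with integrable writhe. Dividing by the random braids of mean writhe zero gives the Bott--Virasoro group (Theorem \ref{ext}). This is our answer to the question in \cite{ka-se}. The extension $\mathcal A$ is modelled on the braided Ptolemy--Thompson group of Funar and Kapoudjian \cite{fu-ka}. For $A_T$ itself we obtain less, as explained in \S4.5.

Several ingredients come from earlier work. The Delaunay rule is the convex hull construction of Epstein and Penner \cite{ep-pe}. Our random tessellation is dual to the ideal Poisson--Voronoi tessellation, which goes back to Bhupatiraju and was studied in \cite{bcp} and \cite{dcelu} as an object invariant under isometries. Poisson measures were introduced into the representation theory of diffeomorphism groups in work such as \cite{vgg}. Averages of braids describe the Calabi invariant, by work of Fathi and of Gambaudo and Ghys \cite{ga-gh}. For moduli spaces of surfaces of finite type, the link between pentagons and the Weil--Petersson class is due to Penner \cite{pe2} and to Arbarello and Cornalba \cite{ar-co}. To our knowledge, the behaviour of the random tessellation under diffeomorphisms has not been considered before.

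Section 2 constructs the tessellation. Section 3 contains the counting formula, the finiteness of the number of flips and the proof of the Main Theorem. Section 4 treats pentagons and braids.

\section{The Delaunay tessellation of a cloud of tangent vectors}

{\bf 2.1. Tessellations and the group $T$.} Let $\D$ be the unit disc, with hyperbolic area $dA=4(1-|z|^2)^{-2}d^2z$ and boundary $S^1=\R/2\pi\Z$. A {\it tessellation} is a locally finite decomposition of $\D$ into ideal triangles. The group $\Homeo$ acts on tessellations by moving the endpoints of the edges. Two tessellations are {\it commensurable} if they differ in only finitely many edges. A {\it flip} replaces an edge by the other diagonal of the quadrilateral formed by the two adjacent triangles.

Let $\tau_0$ be the Farey tessellation and $e_0$ one of its oriented edges. We use two standard facts \cite{pe, im}.
\begin{itemize}
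\item For every tessellation $\tau$ with an oriented edge $e$, there is a unique $h\in\Homeo$ taking $(\tau_0,e_0)$ to $(\tau,e)$.
\item The homeomorphisms $\gamma$ for which $\gamma\tau_0$ is commensurable with $\tau_0$ form Thompson's group $T$, in its piecewise $PSL_2(\Z)$ realisation.
\end{itemize}
This realisation is conjugate in $\Homeo$ to the dyadic one. Translating $m$ on the right, one sees that the Main Theorem holds for all conjugates of $T$ once it holds for one.\\

\noindent{\bf 2.2. Tangent vectors and M\"obius fields.} Let $X=S^1\times(0,\infty)$, where $(x,y)$ stands for the vector $y\,\partial_x$ at $x$. We call $x$ its {\it position} and $y$ its {\it height}. The action
$$g(x,y)=(g(x),g'(x)y)$$
of $\Diff$ preserves the measure $\mu=y^{-2}dx\,dy$.

The M\"obius vector fields form the space $\s$ spanned by $1,\cos x,\sin x$. They are the restrictions to the circle of the affine functions on the plane. Three points of $X$ with distinct positions lie on the graph of a unique element of $\s$.

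Let $\s_+$ be the cone of everywhere positive fields in $\s$. Its elements can be written uniquely as
$$p=\frac{p_z}{s},\qquad p_z(x)=\frac{|e^{ix}-z|^2}{1-|z|^2},\qquad z\in\D,\ s>0.$$
The fields $p_z$ form the unit hyperboloid in $\s$. Hence Lebesgue measure in the basis $1,\cos x,\sin x$ is
\begin{equation}\label{dp}
dp=s^{-4}\,ds\,dA(z).
\end{equation}

Let $\varphi$ be the visual angle seen from $z$. It is a M\"obius coordinate on the circle, and $d\varphi=dx/p_z$. A vector field $f\partial_x$ equals $f_z\partial_\varphi$, where $f_z=f/p_z$. If $f\in\s$, then $f_z$ is a combination of $1,\cos\varphi,\sin\varphi$, and this change of basis has determinant one. Finally, the region above the graph of $p=p_z/s$ has measure
\begin{equation}\label{void}
\mu\{(x,y):y>p(x)\}=\int_{S^1}\frac{dx}{p}=2\pi s.
\end{equation}

\noindent{\bf 2.3. Clouds and their cells.}

\begin{de}
A cloud is a subset $\omega\subset X$ such that:
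\begin{enumerate}
\item distinct points of $\omega$ have distinct positions, and for each $\eta>0$ only finitely many have height at least $\eta$;
\item for all $x_0\in S^1$ and $K>0$, some $(x,y)\in\omega$ satisfies $y>K\,\mathrm{dist}(x,x_0)^2$.
\end{enumerate}
A field $p\in\s$ dominates $\omega$ if $p(x)\geq y$ for all $(x,y)\in\omega$. The points at which equality holds are its contacts. A cell is the set of contacts of a dominating field having at least three contacts. The cloud is generic if every cell has exactly three points.
\end{de}

Diffeomorphisms take clouds to clouds. The positions of a cloud are dense in $S^1$, so a dominating field is nonnegative. By the second condition it cannot vanish. Thus
\begin{equation}\label{pos}
\mbox{\it every field dominating a cloud belongs to $\s_+$.}
\end{equation}
In particular, cells are finite.

\begin{de-pr}\label{del}
Let $\omega$ be a generic cloud. The ideal triangles spanned by the positions of its cells form a tessellation $\tau(\omega)$, called its Delaunay tessellation. Its vertices are exactly the positions of $\omega$.
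\end{de-pr}

\begin{proof}
Let $p\neq q$ be the fields of two cells. The affine function $p-q$ is nonpositive at the contacts of $p$ and nonnegative at those of $q$. In the Klein model the two triangles therefore lie on opposite sides of a line, and their interiors are disjoint.

Suppose that $p$ dominates $\omega$ and that $r\in\s$ is positive somewhere. There is a largest $t\geq0$ such that $p-tr$ dominates. By (\ref{pos}), only finitely many points of $\omega$ are near the graph of this field. By maximality of $t$, it has a contact where $r>0$. It also retains the contacts of $p$ where $r=0$. We call this operation {\it lowering}.

Each $v=(x_v,y_v)\in\omega$ is a contact of $y_v+K(1-\cos(x-x_v))$, which dominates for large $K$. Lowering at most twice gives a cell containing $v$. Next, given a cell $\{u,v,w\}$, lower its field by an $r$ which vanishes at $x_u$ and $x_v$ and is negative at $x_w$. This gives a triangle on the other side of the edge $x_ux_v$.

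It remains to prove local finiteness, since the union of the triangles will then be open and closed in $\D$. Suppose that infinitely many distinct cells each have two positions at distance at least $\delta>0$. Their fields are nonnegative, and their values at these two positions are uniformly bounded. A nonzero nonnegative element of $\s$ cannot have two zeros, so by compactness these fields form a bounded set. A subsequence converges to a dominating field, which is positive by (\ref{pos}). Infinitely many of the cells then lie in a finite set $\omega\cap\{y\geq\eta\}$, which is impossible.
\end{proof}

\noindent{\bf 2.4. The Poisson cloud.} Let $(\Omega,\P)$ be the space of locally finite subsets of $X$, with the law of the Poisson process of intensity $\mu$. The group $\Diff$ acts on $\Omega$ and preserves $\P$. We shall use the Mecke formula \cite[Chapter 4]{la-pe}: for Borel $F\geq0$,
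$$\E\sum_{\substack{v_1,\dots,v_n\in\omega\\ \rm distinct}}F(v_1,\dots,v_n;\omega)=\int_{X^n}\E\,F\big(v_1,\dots,v_n;\omega\cup\{v_1,\dots,v_n\}\big)\,d\mu^n.$$
It shows in particular that a given null subset of $X^n$ almost surely contains no $n$-tuple of distinct points of $\omega$.

\begin{lem}\label{recover}
There is a Borel set $\Omega_0\subset\Omega$ of probability one, consisting of generic clouds, such that distinct elements of $\Omega_0$ have non-commensurable Delaunay tessellations.
\end{lem}

\begin{proof}
The first condition for a cloud holds almost surely, since $\mu\{y\geq\eta\}=2\pi/\eta$. Divide $S^1$ into $n$ equal arcs. The probability that one of them carries no point of height at least $n^{-3/2}$ is at most $ne^{-2\pi\sqrt n}$. The second condition follows by the Borel--Cantelli lemma. The quadruples lying on the graph of a M\"obius field form a null set, so $\omega$ is almost surely generic.

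The commensurability class of $\tau(\omega)$ determines the positions. We show that it almost surely determines the heights as well. By the Mecke formula, it suffices to treat a fixed point $v=(x_v,y_v)$ added to the Poisson process.

Use the coordinate $u=-\cot\frac{x-x_v}{2}$ on $S^1\setminus\{x_v\}$. The process has intensity $y^{-2}du\,dy$ in the corresponding coordinates on $X$. The M\"obius fields through $v$ become the quadratic polynomials with leading coefficient $a=y_v/2$. Translations in $u$ preserve this set of polynomials and act ergodically on the process. The neighbours of $x_v$ in the tessellation therefore form a stationary ergodic point process on $\R$, of some intensity $\rho(a)>0$. Dilating $u$ gives $\rho(a)=a\rho(1)$.

This intensity is finite. Indeed, a positive polynomial with leading coefficient $a$ passing through $(u_0,y_0)$ is at most $(\sqrt{y_0}+\sqrt a\,|u-u_0|)^2$. The region above this curve has measure $2/\sqrt{ay_0}$, and it must be empty if $(u_0,y_0)$ is a neighbour. Hence
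$$\rho(a)\leq\int_0^\infty e^{-2/\sqrt{ay}}\,\frac{dy}{y^2}<\infty.$$
By the ergodic theorem, the number of neighbours with $|u|\leq L$ is almost surely asymptotic to $\rho(1)y_vL$. This determines $y_v$, and it is unaffected by changing finitely many edges.
\end{proof}

\section{Thompson's group $T$ is a lattice}

{\bf 3.1. Counting coincidences.} Let $k=1$ or $2$, and let $\Sigma$ be $[0,1]$ or the closed unit disc of $\R^2$ accordingly. Consider a smooth family $(g_t)_{t\in\Sigma}$ in $\Diff$. Its velocity fields are
$$f_j=(\partial_{t_j}g_t)\circ g_t^{-1},\qquad 1\leq j\leq k.$$

A {\it coincidence} of $\omega$ is a pair $(t,S)$, where $S\subset\omega$ has $k+3$ points and $g_tS$ is contained in a cell of $g_t\omega$. Let $p=p_z/s$ be the field of this cell. Let $\varphi_1,\dots,\varphi_{k+3}$ be the positions of $g_tS$ seen from $z$, in cyclic order. Define
$$\Delta=\det\Big(1,\ \cos\varphi_i,\ \sin\varphi_i,\ \partial_\varphi f_{1,z}(\varphi_i),\dots,\partial_\varphi f_{k,z}(\varphi_i)\Big)_{1\leq i\leq k+3}.$$
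For $k=2$, the sign of $\Delta$ does not depend on which point comes first. The next result is a formula of Kac--Rice type.

\begin{pr}\label{count}
For every Borel weight $W(t,z,s,\varphi)\geq0$ which is symmetric in the $\varphi_i$,
$$\E\sum_{\rm coincidences}W=\int_\Sigma dt\int_\D dA(z)\int_0^\infty s^{k+2}e^{-2\pi s}ds\int_{0<\varphi_1<\dots<\varphi_{k+3}<2\pi}W\,|\Delta|\,d\varphi.$$
Almost surely, every coincidence has $\Delta\neq0$ and $t\notin\partial\Sigma$, and no cell of any $g_t\omega$ has more than $k+3$ points.
\end{pr}

\begin{proof}
Let $C_n$ be the space of $n$-tuples of distinct points of $S^1$, and consider
$$\Psi_n:\Sigma\times\s_+\times C_n\to X^n,\qquad\Psi_n(t,p,x)=\big(g_t^{-1}(x_i,p(x_i))\big)_{1\leq i\leq n}.$$
The source has dimension $k+3+n$ and the target has dimension $2n$. So the image of $\Psi_{k+4}$ is null, as is the image of the restriction of $\Psi_{k+3}$ to $\partial\Sigma$. This proves the assertions about large cells and about the boundary.

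We compute the Jacobian of $\Psi_{k+3}$ at $(t,p,x)$. Since diffeomorphisms preserve $\mu$, we may assume that $g_t$ is the identity at this value of $t$. Use the coordinates $x$ and $\eta=y-p(x)$ on $X$, with this $p$ held fixed. Varying $x_i$ does not change $\eta$. Varying the field in the direction $r\in\s$ changes $\eta$ at rate $r(x_i)$. Varying $t_j$ changes it at rate
$$-(f_j'p-f_jp')(x_i)=-p(x_i)\,\partial_\varphi f_{j,z}(\varphi_i).$$
Hence the pull-back of $\mu^{k+3}$ is
$$\Big|\det\Big(\frac1p,\frac{\cos x}p,\frac{\sin x}p,\partial_\varphi f_{1,z},\dots,\partial_\varphi f_{k,z}\Big)(x_i)\Big|\ \prod_i\frac{dx_i}{p(x_i)}\ dp\,dt.$$
By \S2.2, the determinant has absolute value $s^3|\Delta|$, and $dx_i/p(x_i)=s\,d\varphi_i$. With (\ref{dp}), the pull-back becomes
$$s^{k+2}|\Delta|\,d\varphi\,ds\,dA\,dt.$$

By Sard's theorem, almost every tuple is a regular value. Thus $\Delta\neq0$ at all coincidences almost surely, and almost every tuple has countably many preimages. Now add a given tuple to the Poisson process. Each preimage $(t,p,x)$ is a coincidence with probability $e^{-2\pi s}$, by (\ref{void}) and the invariance of $\P$ under $g_t$. The Mecke formula and the change of variables formula with multiplicities give the result.
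\end{proof}

\noindent{\bf 3.2. Two estimates.} Put $\ell=1-|z|^2$, so that $dA=4\ell^{-2}d^2z$.

\begin{pr}\label{finite}
If $k=1$, the number of coincidences is almost surely finite. If $k=2$, it has finite expectation.
\end{pr}

\begin{proof}
Constants will depend only on the family $(g_t)$. Fix $z$ and put $x_0=\arg z$. For a velocity field $f$, let $q\in\s$ have the same $2$-jet as $f$ at $x_0$, and put $F=f-q$. Replacing $f$ by $F$ does not change $\Delta$, because $\partial_\varphi q_z$ is a combination of $\cos\varphi$ and $\sin\varphi$.

Since $|e^{ix}-e^{ix_0}|\leq2|e^{ix}-z|$, Taylor's formula gives
$$|F(x)|\leq C|e^{ix}-z|^3,\qquad|F'(x)|\leq C|e^{ix}-z|^2.$$
Also $|p_z'/p_z|\leq2/|e^{ix}-z|$. Therefore
$$|\partial_\varphi F_z|=|F'-Fp_z'/p_z|\leq C|e^{ix}-z|^2=C\,\ell\,p_z(x).$$
Expanding the determinant, we get
\begin{equation}\label{bound}
|\Delta|\leq C\,\ell^k\sum_{i_1<\dots<i_k}p_z(x_{i_1})\cdots p_z(x_{i_k}).
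\end{equation}
Recall that $p_z\,d\varphi=dx$.

If $k=2$, then (\ref{bound}) gives $\int|\Delta|\,d\varphi\leq C\ell^2$. This is integrable against $dA$, so Proposition \ref{count} with $W=1$ proves the claim.

If $k=1$, let $W$ be the indicator of the condition that the four heights $p(x_i)$ are at most $R$. This condition reads $|e^{ix_i}-z|^2\leq Rs\ell$. It confines each $x_i$ to an arc of length at most $C\sqrt{Rs\ell}$. Hence
$$\int W|\Delta|\,d\varphi\leq C\sqrt{Rs}\ \ell^{3/2},$$
which is again integrable. So for each integer $R$ there are almost surely only finitely many such coincidences. For each cloud $\omega$, the heights of $g_t\omega$ are bounded uniformly in $t$. A sufficiently large $R$ therefore accounts for all its coincidences.
\end{proof}

\noindent{\bf 3.3. A diffeomorphism makes finitely many flips.}

\begin{theo}\label{flips}
Let $(g_t)_{t\in[0,1]}$ be a smooth path in $\Diff$. For almost every $\omega$, the tessellation $g_t^{-1}\tau(g_t\omega)$ is defined and locally constant outside a finite subset of $(0,1)$. It changes by a finite sequence of flips, one for each coincidence.

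In particular, for every $g\in\Diff$, the tessellations $g\,\tau(\omega)$ and $\tau(g\omega)$ are almost surely commensurable.
\end{theo}

\begin{proof}
Fix a triple $S\subset\omega$, and let $p_t$ be the M\"obius field through $g_tS$. The set of $t$ for which $p_t$ dominates $g_t\omega$ is closed.

Suppose that $t$ belongs to this set and that $p_t$ has no fourth contact. By (\ref{pos}), all but finitely many points of $g_t\omega$ have height less than $\frac12\min p_t$. The remaining points outside $g_tS$ are strictly below the graph. So domination persists at nearby times. It follows that $S$ can start or stop being a cell only at a coincidence containing it. By Proposition \ref{finite}, there are finitely many coincidences.

For a quadruple $Q\subset\omega$, listed in cyclic order, write $g_tQ=\{(x_i,y_i)\}$ and put
\begin{equation}\label{delta}
\delta_Q(t)=\det(1,\cos x_i,\sin x_i,y_i)_{1\leq i\leq4}.
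\end{equation}
At a coincidence $(t_0,Q)$ this function vanishes, and its derivative is a nonzero multiple of $\Delta$. So it changes sign. Near $t_0$, a triple in $Q$ is a cell exactly when the fourth point lies below its field. For one sign of $\delta_Q$ this selects the two triangles along one diagonal, and for the other sign the two triangles along the other diagonal. This is a flip. Simultaneous flips, if there are any, occur in quadrilaterals with disjoint interiors.

The last assertion follows because every $g$ is joined to the identity by a smooth path.
\end{proof}

\noindent{\bf 3.4. Proof of the Main Theorem.} For $\omega\in\Omega_0$, choose an oriented edge $e(\omega)$ of $\tau(\omega)$ in a Borel way. For instance, enumerate $\omega$ by decreasing height, breaking ties by position, and take the first pair that spans an edge. Let $h_\omega\in\Homeo$ take $(\tau_0,e_0)$ to $(\tau(\omega),e(\omega))$.

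The Borel map
$$\Omega_0\times T\to\Homeo,\qquad(\omega,\gamma)\mapsto h_\omega\gamma,$$
is injective. Indeed, $h_\omega\gamma\tau_0$ is commensurable with $\tau(\omega)$, so it determines $\omega$ by Lemma \ref{recover}. Define $m$ as the image of the product of $\P$ with counting measure on $T$, and put
$$\mathcal F=\{h_\omega:\omega\in\Omega_0\}.$$
This set is Borel, being an injective Borel image. Right invariance and the second assertion of the Main Theorem are now clear.

Fix $g\in\Diff$. For almost every $\omega$, both $\omega$ and $g\omega$ belong to $\Omega_0$, and Theorem \ref{flips} shows that
\begin{equation}\label{coc}
c(g,\omega)=h_{g\omega}^{-1}\,g\,h_\omega
\end{equation}
takes $\tau_0$ to a commensurable tessellation. Thus $c(g,\omega)\in T$. In the coordinates $(\omega,\gamma)$, left translation by $g$ is
$$(\omega,\gamma)\mapsto(g\omega,\ c(g,\omega)\gamma).$$
It preserves the product measure, since $g$ preserves $\P$.\hfill$\square$\\

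\noindent{\bf 3.5. Induction from $T$.} By (\ref{coc}), we have $c(gg',\omega)=c(g,g'\omega)\,c(g',\omega)$ almost surely.

\begin{theo}\label{ind}
Let $\pi$ be a unitary representation of $T$ on a separable Hilbert space $\mathcal K$. The formula
$$(U_\pi(g)\xi)(g\omega)=\pi(c(g,\omega))\,\xi(\omega)$$
defines a strongly continuous unitary representation of $\Diff$ on $L^2(\Omega;\mathcal K)$.
\end{theo}

\begin{proof}
The cocycle identity and the invariance of $\P$ show that $U_\pi$ is a unitary representation. The map $c$ is jointly Borel on its domain, so the matrix coefficients are Borel by Fubini's theorem. A Borel homomorphism between Polish groups is continuous \cite[Theorem 9.10]{ke}.
\end{proof}

The regular representation of $T$ induces the representation by left translation on $L^2(\Homeo,m)$. As with ordinary lattices, analytic properties pass to the discrete subgroups of the ambient group.

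\begin{cor}\label{me}
Let $\Gamma\subset\Diff$ be discrete in the uniform topology. Then $\Gamma$ and $T$ have commuting free measure-preserving actions on $(\Homeo,m)$, both with Borel fundamental domains, and the domain of $T$ has finite measure. In particular $\Gamma$ has the Haagerup property.
\end{cor}

\begin{proof}
The group $\Gamma$ is countable and closed in $\Homeo$, so its cosets have a Borel transversal. This gives the first assertion. It follows that $L^2(m)$ is a multiple of the regular representation of $\Gamma$. For each $\gamma\in T$, the probability
$$\P\{c(g,\cdot)=\gamma\}=m(g\mathcal F\cap\mathcal F\gamma)$$
therefore tends to zero as $g\to\infty$ in $\Gamma$.

By Farley's theorem \cite{fa}, there are normalised positive definite functions $\psi_n\in c_0(T)$ converging pointwise to $1$. The functions $g\mapsto\E\,\psi_n(c(g,\omega))$ have the same properties on $\Gamma$.
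\end{proof}

\section{The Bott--Virasoro group and random braids}

{\bf 4.1. The algebraic number of flips.} Cut the circle at $0$, so that the vertices of a tessellation are linearly ordered. A flip in a quadrilateral $a<b<c<d$ is given the sign $+1$ if it replaces $ac$ by $bd$, and $-1$ otherwise.

The five triangulations of a pentagon with vertices $1<\dots<5$ form the cycle
\begin{equation}\label{pent}
\{13,14\}\to\{14,24\}\to\{24,25\}\to\{25,35\}\to\{35,13\}\to\{13,14\}.
\end{equation}
Its signs are $+,+,+,-,-$, with sum $1$. This oriented cycle is unchanged by a cyclic relabelling of the vertices, so it depends only on the orientation of $\D$.

For a smooth loop $\lambda=(g_t)$ in $\Diff$, let $N_\lambda(\omega)$ be the sum of the signs of the flips of $g_t^{-1}\tau(g_t\omega)$.

\begin{lem}\label{stokes}
There is a universal sign $\varepsilon=\pm1$ with the following property. If $\lambda$ bounds a smooth disc $(g_t)_{t\in\Sigma}$, then almost surely
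$$N_\lambda=\varepsilon\sum\mathrm{sgn}\,\Delta,$$
where the sum runs over the five-point coincidences of the disc. In particular $N_\lambda$ is integrable.
\end{lem}

\begin{proof}
For a quadruple $Q\subset\omega$, let $Z_Q$ be the set of $t\in\Sigma$ such that $g_tQ$ lies in a cell. It is a compact subset of $\{\delta_Q=0\}$, where we list $Q$ in increasing order in (\ref{delta}).

By Sard's theorem and the Mecke formula, almost surely every $Q$ is a regular value of $\Psi_4$ and of its restriction to $\partial\Sigma$. By the derivative computation in Proposition \ref{count}, this means that near $Z_Q$ the set $\{\delta_Q=0\}$ is a smooth curve with $d\delta_Q\neq0$, transverse to $\partial\Sigma$. We coorient it in the direction of the positive flip. At a parameter where the cell is exactly $g_tQ$, the set $Z_Q$ is locally the whole curve, by (\ref{pos}).

Now let $(t_0,S)$ be a five-point coincidence, with field $p$. Write $g_tS=\{(x_i(t),y_i(t))\}$, and put $\eta_i(t)=y_i(t)-p(x_i(t))$. Identify $\s$ with a subspace of $\R^5$ by evaluation at the points $x_i(t_0)$. Since $\Delta\neq0$, the differential
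$$d\eta(t_0):\R^2\to\R^5/\s$$
is an isomorphism. Orient the target by $\det(1,\cos x_i,\sin x_i,\,\cdot\,,\,\cdot\,)$. Then this isomorphism has the sign of $\Delta$.

For each of the five quadruples $Q\subset S$, the fifth point therefore crosses the field of $Q$ transversally as $t$ moves along $\{\delta_Q=0\}$. So $Z_Q$ ends at $t_0$. The map $d\eta$ sends its tangent ray to the ray in $\R^5/\s$ on which four heights vanish and the fifth is negative.

These five rays divide the plane into five sectors, one for each triangulation of the pentagon. A positive turn around the origin describes the cycle (\ref{pent}) or its inverse. Which of the two occurs is independent of the positions, since the space of cyclically ordered $5$-tuples is connected. This defines $\varepsilon$. A small positive circle around $t_0$ thus meets the five arcs with total sign $\varepsilon\,\mathrm{sgn}\,\Delta$.

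We have shown that each $Z_Q$ is a compact cooriented $1$-manifold whose endpoints lie on $\partial\Sigma$ or at five-point coincidences containing $Q$. Its signed intersection with $\partial\Sigma$ equals the sum of its signed intersections with small circles around its interior endpoints. By Proposition \ref{finite}, only finitely many $Z_Q$ have endpoints. Summing over $Q$ proves the formula, and the same proposition gives integrability.
\end{proof}

\noindent{\bf 4.2. The mean number of pentagons.}

\begin{theo}\label{mean}
If $\lambda$ bounds a smooth disc $(g_t)_{t\in\Sigma}$ with velocity fields $f_1,f_2$, then
$$\E\,N_\lambda=\varepsilon\,\frac{6}{\pi^2}\int_\Sigma\Theta(f_1,f_2)\,dt_1\,dt_2.$$
\end{theo}

\begin{proof}
Apply Proposition \ref{count} to the coincidences of each sign. By Lemma \ref{stokes},
\begin{equation}\label{start}
\varepsilon\,\E\,N_\lambda=\frac{24}{(2\pi)^5}\int_\Sigma dt\int_\D dA(z)\int_{0<\varphi_1<\dots<\varphi_5<2\pi}\Delta\,d\varphi,
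\end{equation}
and the integral converges absolutely.

{\it The integral over the angles.} For periodic functions put $\beta(U,V)=\int U\,dV$. Let $U^\perp$ be $U$ with its Fourier modes $0$ and $\pm1$ removed. Replacing $f_{j,z}$ by $f_{j,z}^\perp$ does not change $\Delta$.

De Bruijn's formula \cite{br} states that the integral of $\det(u_j(\varphi_i))_{i,j\leq5}$ over the ordered simplex is the Pfaffian of the skew $6\times6$ matrix with entries
$$a_{ij}=\iint u_i(\varphi)u_j(\psi)\,\mathrm{sgn}(\psi-\varphi)\,d\varphi\,d\psi,\qquad a_{i6}=\int u_i\qquad(i,j\leq5).$$
In our case $u_1=1$, and $u_2,\dots,u_5$ are the derivatives of
$$U_2=\sin\varphi,\qquad U_3=-\cos\varphi,\qquad U_4=f_{1,z}^\perp,\qquad U_5=f_{2,z}^\perp.$$
So $a_{16}=2\pi$, the other $a_{i6}$ vanish, and $a_{ij}=2\beta(U_i,U_j)$ for $2\leq i,j\leq5$. We have $\beta(U_2,U_3)=\pi$, and $U_2,U_3$ are $\beta$-orthogonal to $U_4,U_5$. The Pfaffian is $a_{16}a_{23}a_{45}$, which gives
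\begin{equation}\label{angles}
\int\Delta\,d\varphi=8\pi^2\,\beta(f_{1,z}^\perp,f_{2,z}^\perp).
\end{equation}

{\it The integral over the disc.} Write $f=\sum\hat f(n)e^{inx}$. On vector fields modulo $\s$, consider the Hermitian product
$$\langle f_1,f_2\rangle=\sum_{n\geq2}(n^3-n)\,\hat f_1(n)\overline{\hat f_2(n)}.$$
It is M\"obius invariant, and $\Theta=4\pi\,\mathrm{Im}\langle\,\cdot\,,\cdot\,\rangle$. The completion is the discrete series representation of $PSL_2(\R)$ on square integrable holomorphic quadratic differentials, through $f\mapsto\sum_{n\geq2}(n^3-n)\hat f(n)\zeta^{n-2}d\zeta^2$.

Normalise Haar measure as $dA$ times the probability measure on the rotation group. The formal degree of this representation is then $3/4\pi$. For every unit vector $e$, Schur's orthogonality relation therefore reads
$$\int_{PSL_2(\R)}\langle\gamma f_1,e\rangle\langle e,\gamma f_2\rangle\,d\gamma=\frac{4\pi}3\,\langle f_1,f_2\rangle.$$
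If $(e_n)_{n\geq2}$ is the orthonormal basis of Fourier modes, then
$$\beta(f_1^\perp,f_2^\perp)=4\pi\,\mathrm{Im}\sum_{n\geq2}\frac{\langle f_1,e_n\rangle\langle e_n,f_2\rangle}{n^2-1}.$$
The field $f_z$ is the image of $f$ under a M\"obius map taking $z$ to $0$. Since $\sum_{n\geq2}(n^2-1)^{-1}=3/4$, we obtain
\begin{equation}\label{disc}
\int_\D\beta(f_{1,z}^\perp,f_{2,z}^\perp)\,dA(z)=\pi\,\Theta(f_1,f_2).
\end{equation}
Combining (\ref{start}), (\ref{angles}) and (\ref{disc}) gives the constant $24\,(2\pi)^{-5}\cdot8\pi^2\cdot\pi=6/\pi^2$.
\end{proof}

\begin{remark}
The same constant appears for surfaces of finite type. There the pentagon cycle is dual to $12\kappa_1$ \cite{ar-co}, and by a theorem of Wolpert $\kappa_1$ is the Weil--Petersson class divided by $2\pi^2$.
\end{remark}

\noindent{\bf 4.3. The braided Ptolemy groupoid.} We recall a construction from \cite{fu-ka, fu-se}. Let $\tau$ and $\tau'$ be commensurable, and let $\Pi$ be a finite ideal polygon, triangulated by both, outside which they agree. Let $n$ be the number of diagonals in a triangulation of $\Pi$.

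Placing one puncture on each diagonal, a triangulation determines a contractible subset of the space of $n$ unordered distinct points inside $\Pi$. A {\it morphism} $\tau\to\tau'$ is a homotopy class of paths between these two subsets, taken in the direct limit over $\Pi$. This defines a groupoid on which $\Homeo$ acts.

The automorphism group of each tessellation is a copy of $B_\infty$. The {\it writhe} $w:B_\infty\to\Z$ is the homomorphism taking each positive half-twist to $1$. It is invariant under conjugation by morphisms and under the action of $\Homeo$. The pairs consisting of $\gamma\in T$ and a morphism $\gamma\tau_0\to\tau_0$ form the braided Ptolemy--Thompson group, an extension of $T$ by $B_\infty$.

A flip defines a canonical morphism, obtained by sliding the puncture to the point where the two diagonals cross. Opposite flips give inverse morphisms, and flips in quadrilaterals with disjoint interiors commute. Along the cycle (\ref{pent}), the two punctures travel in the same direction around the small pentagon cut out by the five diagonals. One advances by three sides and the other by two, so they are exchanged by a half-twist.

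Every closed sequence of flips in a polygon is a product of conjugates of commutation squares and pentagon cycles, since the associahedron is simply connected. It follows that, for a universal sign $\varepsilon'$,
\begin{equation}\label{writhe}
w(\mbox{braid of a closed sequence of flips})=\varepsilon'\cdot(\mbox{sum of its signs}).
\end{equation}

\noindent{\bf 4.4. The extension of $\Diff$.} Let $\mathcal E$ be the set of pairs $(g,b)$, where $g\in\Diff$ and $b$ is a measurable family of morphisms
$$b(\omega):g\,\tau(\omega)\to\tau(g\omega),$$
defined up to null sets. Such morphisms exist by Theorem \ref{flips}. The product
$$(g,b)(g',b')=\big(gg',\ \omega\mapsto b(g'\omega)\circ g(b'(\omega))\big)$$
makes $\mathcal E$ a group. Through the maps $h_\omega$, the kernel of $\mathcal E\to\Diff$ is identified with the group of {\it random braids}, that is, measurable maps $\Omega\to B_\infty$.

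Let $\mathcal B$ be the subgroup of random braids with integrable writhe. It is normal in $\mathcal E$. The mean writhe
$$\bar w:\mathcal B\to\R,\qquad\bar w(b)=\E\,w(b(\omega)),$$
is a surjective homomorphism. It is invariant under conjugation by $\mathcal E$, because $\P$ is invariant.

A smooth path $(g_t)$ from the identity to $g$ has a canonical {\it lift} to $\mathcal E$: compose the flips of $g_t^{-1}\tau(g_t\omega)$, and apply $g$. The lift is unchanged by reparametrisation, so we may also use piecewise smooth paths. The product of the lifts of $(g_t)$ and $(g'_t)$ is the lift of $(g'_t)$ followed by $(g_tg')$. The inverse of the lift of $(g_t)$ is the lift of $(g_{1-t}g^{-1})$. Thus the lifts form a subgroup $\mathcal L$ of $\mathcal E$. We define
$$\mathcal A=\mathcal B\,\mathcal L.$$

Let $\mathrm{Vir}$ be the Bott--Virasoro group, the central Lie group extension of $\Diff$ by $\R$ with Lie algebra cocycle $\frac6{\pi^2}\Theta$. This cocycle vanishes on $\s$. We normalise the extension, by a real multiple of the Euler class, so that it splits over $PSL_2(\R)$.

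\begin{theo}\label{ext}
There is an exact sequence $1\to\mathcal B\to\mathcal A\to\Diff\to1$, and a surjective morphism of extensions
$$\begin{array}{ccccccccc}
1&\to&\mathcal B&\longrightarrow&\mathcal A&\longrightarrow&\Diff&\to&1\\
&&\ \ \ \downarrow{\scriptstyle\pm\bar w}&&\downarrow&&\|&&\\
0&\to&\R&\longrightarrow&\mathrm{Vir}&\longrightarrow&\Diff&\to&1.
\end{array}$$
In particular $\mathcal A/\ker\bar w\cong\mathrm{Vir}$.
\end{theo}

\begin{proof}
The loop of rotations makes no flips, so its lift is trivial. It generates $\pi_1(\Diff)$. Hence the lift of any loop is also the lift of a contractible loop $\lambda$. By (\ref{writhe}), this random braid has writhe $\varepsilon'N_\lambda$. It belongs to $\mathcal B$ by Lemma \ref{stokes}. This proves exactness.

The group $\mathcal A/\ker\bar w$ is therefore a central extension of $\Diff$ by $\R$. Each of its elements is the product of a real number and the lift of a path, and lifts multiply by concatenation as above. The loop of rotations lifts to $0$. By Theorem \ref{mean}, the boundary of a disc lifts to
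$$\varepsilon\varepsilon'\,\frac6{\pi^2}\int_\Sigma\Theta(f_1,f_2)\,dt.$$
These rules determine the extension.

In $\mathrm{Vir}$, lift a path by lifting its velocity field $f$ to $(f,0)$. These are the horizontal lifts for the right invariant connection whose curvature is $\frac6{\pi^2}\Theta$, up to sign (compare \cite[\S4.4]{pr-se}). They multiply by concatenation, and the holonomy around a disc is the integral of the curvature. The loop of rotations has a closed lift, because the extension splits over $PSL_2(\R)$. Thus $\mathrm{Vir}$ obeys the same rules, after possibly changing the sign of its centre.
\end{proof}

\begin{remark}
The Burau operator of a braid $b$ with parameter $\mathbf t$ has determinant $(-\mathbf t)^{w(b)}$. For a random braid, the mean of $\log|\det|$ is therefore $\bar w(b)\log|\mathbf t|$. So the mean writhe plays the role that the determinant plays in \cite{ka-se}.
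\end{remark}

\noindent{\bf 4.5. Concluding remarks.} Given any countable extension of $T$, the measurable lifts of the maps $c(g,\cdot)$ form an extension of $\Diff$. In particular, $A_T$ also gives an extension by random braids. We have not determined whether its discrete Godbillon--Vey cocycle can be averaged. The pentagon cocycle used here represents twelve times the Euler class on $T$, up to sign \cite{fu-se}. Theorem \ref{mean} should therefore be read as a statement about this canonical cocycle, and not as a transfer map on all of $H^2(T)$. A similar distinction is needed for the lattice $PSL_2(\Z)$, on which the real Euler class of $PSL_2(\R)$ vanishes.

We do not know whether $\Diff$ acts ergodically on $(\Homeo,m)$, or whether its commutant on $L^2(m)$ is generated by the right translations by $T$. A related problem is to decide when the induced representation $U_\pi$ is irreducible, especially for the representations of Jones.

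\end{document}
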